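# An exact solution of topological QCD on algebraic surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We evaluate in closed form the instanton correlation functions of twisted $N=2$ QCD with gauge group $SU(r)$, for every $r$ and for any number of fundamental hypermultiplets with independent masses and $spin^c$ structures. The formula is proved for all projective surfaces with $b_1=0$ and $p_g>0$. It implies the algebraic form of the Mariño–Moore conjecture and the Göttsche–Kool conjecture on virtual Segre numbers in every rank.

## 1. Introduction

Hyun, Park and Park [1] showed that $N=2$ QCD can be twisted on a four-manifold once a $spin^c$ structure is chosen for each hypermultiplet. They found the monopole equations, computed the dimension of the moduli space and defined the correlation functions. They also argued that the fixed points of the flavour symmetry should reduce these correlation functions, for general gauge groups, to abelian Seiberg–Witten invariants. They gave no formula there.

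Formulas were later obtained from the low energy effective theory. After Witten's work [2], this was done for $SU(2)$ in [3,4] and for pure $SU(r)$ by Mariño and Moore [5]. Furrer and Singh [6], extending [7], recently treated $SU(r)$ with $N_f<2r$ equal masses and found closed forms for $r=3$. The equality of their expressions with integrals over moduli spaces is stated as a conjecture.

On algebraic surfaces these integrals have a rigorous definition, and Mochizuki [8] reduced them to iterated residues of integrals over Hilbert schemes. Göttsche, Nakajima and Yoshioka [9] evaluated the residue for pure $SU(2)$. For general $r$ and equal masses, Göttsche and Kool [10] conjectured the shape of the answer, with a number of undetermined algebraic functions. Göttsche [11] conjectured the explicit answer for the pure theory. Oberdieck [12] treated K3 surfaces, and Kool, Manschot and Thomas [13] recently proved part of the conjecture of [10] for $r=2$.

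In this paper we evaluate these integrals for all $r$ and all descendent observables. The result is Eq. (2.9). The key observation is that the sum over vortices in one step of Mochizuki's formula adds one node to a rational Seiberg–Witten curve. This allows an induction on $r$ with a single contour deformation at each step.

Section 2 fixes the definitions and states the formula. Section 3 proves it for $r=1$, and Section 4 carries out the induction. Section 5 specializes it to topological QCD and derives the two conjectures.

Several ideas come from earlier work. Moving Mochizuki's residue along a family of singular curves is the method of [9] in rank two, and the regularity at superconformal points goes back to [14]. Rational curves describe the $N=1$ vacua of the physical theory [15], and the abelian theory with a general potential was solved at leading order in [16]. Equation (3.2) is a global form of Nekrasov's $qq$-character identity [17]. Its leading order is also used in [18], which completed the computation of the equal mass series in rank one begun in [19,20]. Joyce has announced in lectures a structure theorem in all ranks in terms of universal functions. We do not use it.

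## 2. The Massive Topological QCD

### 2.1. The Observables

Let $X$ be a smooth complex projective surface with $b_1=0$ and $p_g>0$. Let $K$ be its canonical class, and put
$$\chi=\chi(\mathcal O_X),\qquad \hat A=\chi-K^2/8,\qquad \hat A(X)=1+\hat A\,\mathrm{pt}.$$
Fix a polarization $H$. Let $\mathcal M$ be the moduli space of Gieseker semistable sheaves $E$ of rank $r$ with Chern classes $c=c_1$ and $c_2$. We assume that all these sheaves are stable. Then $\mathcal M$ has a virtual class of complex dimension $d$, where
$$d=2rc_2-(r-1)c^2-(r^2-1)\chi .$$
We also put $k=c_2-\frac12c^2-r\hat A$. The Chern character of the (possibly twisted) universal sheaf $\mathbb E$ is normalized by $c_1(\mathbb E)=c$.

A *potential* is a holomorphic germ at $x=0$ with values in $H^*(X,\mathbb C)$,
$$\mathbf U(x)=\sum_l\mathbf U_{[l]}x^l=U(x)+V(x)+W(x)\,\mathrm{pt},$$
where $U$ and $W$ are scalar and $V$ takes values in $H^2$. For a family $E$ of sheaves on $X$, define
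$$P_{\mathbf U}(E)=\exp\Big(-\sum_{l\ge0} l!\,\Big[\int_X\mathbf U_{[l]}\,\mathrm{ch}(E)\hat A(X)\Big]_l\Big),\qquad 
\langle P_{\mathbf U}\rangle=\int_{[\mathcal M]^{\rm vir}}P_{\mathbf U}(\mathbb E).\tag{2.1}$$
Here $[\ ]_l$ is the part of complex degree $l$ on the base. Differentiating in $\mathbf U$ produces every polynomial in the slant products of $\mathrm{ch}(\mathbb E)$.

The class $P_{\mathbf U}(E)$ is multiplicative in $E$ and in $\mathbf U$. Tensoring $E$ by a line bundle of class $b$ on $X$ replaces $\mathbf U$ by $e^b\mathbf U$. Tensoring by a character $e^s$ replaces $\mathbf U(x)$ by $\mathbf U(x+s)$. By Riemann–Roch, the potential $\mathrm{ch}(\alpha)e^{-K/2}\log g(x)$ gives the multiplicative class of $-R\Gamma(\alpha\otimes E)$ associated with $g$.

Now give the $f$-th hypermultiplet of [1] a mass $m_f$ and a $spin^c$ structure $\mathfrak c_f=2l_f-K$. The flavour torus fixes the locus on which the spinors vanish, and the normal bundle of this locus is the sum of the Dirac index bundles [4,13]. Up to the factor $\prod_fm_f^{-\chi(E\otimes l_f)}$, its contribution is (2.1) with
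$$\mathbf U=\sum_fe^{\mathfrak c_f/2}\log(1+x/m_f).\tag{2.2}$$
Observables are inserted by adding polynomials to $\mathbf U$. These are the *instanton correlation functions* that we compute.

### 2.2. The Seiberg–Witten Invariants and Mochizuki's Formula

Write $SW(a)$ for the invariant of the $spin^c$ structure labelled by $a\in H^2(X,\mathbb Z)$, whose determinant is $\tilde a=2a-K$. We use three known facts.

**(i)** There are finitely many basic classes. They are algebraic and satisfy $a^2=aK$. Moreover $SW(K-a)=(-1)^\chi SW(a)$ [8,21].

**(ii)** On a minimal surface $K^2\geq0$, and the basic classes are rational multiples of $K$ modulo torsion. After a blow-up with exceptional class $D$, the basic classes are $a$ and $a+D$, both with invariant $SW(a)$ [21].

**(iii)** The function $\sum_a(-1)^{aK}SW(a)e^{a\cdot\alpha}$ on $H^2(X,\mathbb C)$ vanishes to order at least $\chi-K^2-2$ at $\alpha=0$. See [14] and [9, §2].

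Let $\mathcal I_i$ be the universal ideal sheaf on $X\times X^{[n_i]}$. Put $E_i=\mathcal I_i(a_i)e^{s_i}$, where $s_i=-t_i+\sum_{j<i}t_j/(r-j)$ and $t_r=0$. Define
$$\begin{aligned}
\mathsf M_r=\sum\prod_{i<r}SW(a_i)\ \mathrm{Coeff}_{t_1^0}\cdots\mathrm{Coeff}_{t_{r-1}^0}\int_{\prod X^{[n_i]}}&P_{\mathbf U}(\oplus E_i)\prod_{i<r}t_i^{\sum_{j\ge i}\chi(E_j)}\mathrm{Eu}\big(\mathcal O(a_i)^{[n_i]}\big)\\
&\times\prod_{i<j}\frac{\mathrm{Eu}\big(R\mathrm{Hom}(E_i,E_j)+R\mathrm{Hom}(E_j,E_i)\big)}{\mathrm{Eu}\big(R\Gamma(E_j)e^{-s_i}\big)}.
\end{aligned}\tag{2.3}$$
The sum runs over all $a_i,n_i$ for which $\oplus E_i$ has Chern classes $c,c_2$. The Laurent expansion in $t_{r-1}$ is taken first.

Mochizuki's theorem [8, Thm. 7.5.2], in the form given in [10, §2.1], says that
$$\langle P_{\mathbf U}\rangle=(-1)^{r-1}r\,\mathsf M_r\tag{2.4}$$
once $E$ has been twisted by a large multiple of $H$. More precisely, the theorem assumes that $\chi(E)>(r-2)\chi$ and that the reduced Hilbert polynomial of $E$ exceeds that of $K$. It keeps the terms in which each $E_i$, $i<r$, has smaller reduced Hilbert polynomial than $\oplus_{j>i}E_j$. By (i), a large twist makes all of these conditions automatic. The theorem is proved on the stack of oriented sheaves, so a universal sheaf on $\mathcal M$ itself is not needed.

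### 2.3. The Curve and the Formula

For small $v$ and $\gamma$, put
$$x=v+\gamma(w+w^{-1}).$$
A function of $x$ has an expansion $f=f_0+\sum_{l>0}f_l(w^l+w^{-l})$. We write
$$f_+(w)=\sum_{l>0}f_lw^l,\qquad f^{\rm ev}=\sum_{l>0}f_{2l},\qquad (f,g)=\sum_{l>0}l\,f_l\,g_l .$$
Products of two classes in $H^2$ are intersection numbers. The function $\ell_u=\log\big[(1-uw)(1-u/w)\big]$ satisfies
$$(f,\ell_u)=-f_+(u),\qquad (\ell_u,\ell_{u'})=-\log(1-uu'),\qquad \ell_u^{\rm ev}=\tfrac12\log(1-u^2).\tag{2.5}$$

Define
$$T=rv-\gamma U_1,\qquad \tau(w)=\tfrac12\big(U_+(1/w)-U_+(w)\big),\qquad \theta=r\log w+\tau .$$
The *nodes* $w_1,\dots,w_{r-1}$ are the solutions of $\theta(w_j)=\pi\mathrm i j$ near $e^{\pi \mathrm ij/r}$. They determine a function $\nu$ of $x$, whose coefficients $\nu_l$ vanish at $\gamma=0$, through
$$2\sinh\theta=(w-w^{-1})\,e^{\nu}\prod_j\big(w+w^{-1}-w_j-w_j^{-1}\big).\tag{2.6}$$
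Put $\psi=V-K\nu$. Put also $\hat\nu=\nu_0+2\nu^{\rm ev}$, which is the mean of the values of $\nu$ at $w=\pm1$. Set
$$\begin{aligned}
G={}&kU_0+\big(\tfrac\chi2-\tfrac{K^2}8\big)(U,U)-rW_0+(W,U)-\tfrac12(\psi,\psi)-c\psi_0-K\psi^{\rm ev}+(2-\chi)\hat\nu,\\
N_j={}&(-1)^{a_jK}SW(a_j)\,(w_j-w_j^{-1})^{K^2+2-\chi}\,w_j^{\tilde a_j(K-c)}\,e^{-a_j\psi_+(w_j)-(K-a_j)\psi_+(1/w_j)},\\
\Gamma_{ij}={}&(1-w_iw_j)^{a_ia_j}\big(1-\tfrac{w_i}{w_j}\big)^{a_i(K-a_j)}\big(1-\tfrac{w_j}{w_i}\big)^{(K-a_i)a_j}\big(1-\tfrac1{w_iw_j}\big)^{(K-a_i)(K-a_j)},
\end{aligned}\tag{2.7}$$
and
$$\mathcal S=\sum_{a_1,\dots,a_{r-1}}\prod_jN_j\prod_{i<j}\Gamma_{ij},\qquad \Omega=\epsilon\,\gamma^{-d}e^G\,\mathcal S,\qquad \epsilon=\mathrm i^{\,d+(r-1)(cK-\chi)}=\pm1 .\tag{2.8}$$
The equation $T=0$ determines $v$ as a power series in $\gamma$.

**Theorem.** *For every $r\geq1$ and every potential,*
$$\langle P_{\mathbf U}\rangle=(-1)^{r-1}r\,I_r,\qquad I_r=\operatorname*{Res}_{\gamma=0}\frac{d\gamma}{\gamma}\ \frac{\Omega}{\partial_vT}\bigg|_{T=0}.\tag{2.9}$$

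We record one Jacobian. Put $q=\gamma^{2r}e^{-U_0}$ and $\dot\theta=w\partial_w\theta$. The identity $lU_l=\gamma\big((\partial_xU)_{l-1}-(\partial_xU)_{l+1}\big)$ gives $\dot\theta(\pm1)=r-\gamma(\partial_xU)_1\mp\gamma(\partial_xU)_0$. Hence, along $T=0$,
$$\frac{d\log q}{d\log\gamma}=\frac{2\,\dot\theta(1)\dot\theta(-1)}{\partial_vT},\qquad \dot\theta(1)\dot\theta(-1)=e^{2\hat\nu}\prod_j\big[-(w_j-w_j^{-1})^2\big].\tag{2.10}$$
The second equality follows by differentiating (2.6).

### 2.4. Changing the Twist

On the circle $|w|=2$ the form $\log(1-e^{-2\theta})\,d\theta$ is exact. By (2.6),
$$1-e^{-2\theta}=(1-w^{-2})\,e^{\nu-\tau}\prod_j(1-w_j/w)\big(1-1/(w_jw)\big).$$
The vanishing of its period therefore reads
$$r\nu_0=(\nu,U)-U^{\rm ev}-\tfrac12\sum_j\big(U_+(w_j)+U_+(1/w_j)\big).$$
The substitution $\mathbf U\to e^b\mathbf U$ sends $V$ to $V+bU$ and $W$ to $W+bV+b^2U/2$. By the last identity, it adds
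$$-rb\psi_0-\big(cb+\tfrac r2b^2\big)U_0+\sum_jb\tilde a_j\,\tau(w_j)\tag{2.11}$$
to the logarithm of each term of $\Omega$.

For integral $b$, compare this with the substitution $E\to E\otimes b$. Apart from its effect on $\epsilon$, the latter adds (2.11) with $\tau(w_j)$ replaced by $-r\log w_j$. Since $\theta(w_j)=\pi\mathrm ij$, the two results differ by $(-1)^{bKr(r-1)/2}$, which is exactly the change of $\epsilon$.

Thus both sides of (2.9) behave in the same way under twisting. By (2.4), it remains to prove that
$$\mathsf M_r=I_r\qquad\text{if } r=1\text{ or }\chi(E)>(r-2)\chi.\tag{2.12}$$
This statement no longer refers to stability.

## 3. The Abelian Theory

For $r=1$ we may take $c=0$ by §2.4. Then $\mathcal M=X^{[n]}$ and $\mathbb E=\mathcal I$. In this section a prime denotes $\partial_x$, and $\mathsf e=c_2(X)$, so that $\hat A\,\mathrm{pt}=(2\mathsf e-K^2)/24$.

### 3.1. The Loop Equation

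Write $\mathrm{tr}\,x^l=l!\,\mathrm{ch}_l(\mathcal I-\mathcal O)$ and $\mathbf R=U+V'+W''\mathrm{pt}$. Then
$$P^\circ:=P_{\mathbf U}(\mathcal I-\mathcal O)=\exp\Big(-\int_X\mathrm{tr}\,\big(\partial^{-2}+\hat A\,\mathrm{pt}\big)\mathbf R\Big).$$
Let $\mathbb D$ be the polynomial ring in the formal slant products of $\mathrm{ch}_l(\mathcal I)$, $l\ge2$. The series $Z(\mathbf R)=\sum_n(-q)^n\int_{X^{[n]}}P^\circ$ encodes a sequence of linear functionals on $\mathbb D$, one for each $n$.

Put $Y(x)=x\,c_{-1/x}(\mathcal I)$, and let $\Delta$ be the class of the diagonal of $X$. Inserting $(Y(x)/x)^{\pm1}$ in $Z$ is the same as making the shift
$$\mathbf R\to\mathbf R\pm\Delta\,\sigma_x,\qquad \sigma_x(s)=(x-s)^{-2}-6\hat A\,\mathrm{pt}\,(x-s)^{-4}.\tag{3.1}$$
Indeed, $(\partial_s^{-2}+\hat A\,\mathrm{pt})\sigma_x=-\log(x-s)$.

The nested Hilbert scheme $X^{[n,n+1]}$ is the projectivization of $\mathcal I_n$ over $X\times X^{[n]}$, and also that of $\mathcal Ext^1(\mathcal I_{n+1},K)$ over $X\times X^{[n+1]}$. In each case a two-term locally free resolution presents it as the zero locus of a regular section in a projective bundle [22]. Let $s$ be the first Chern class of the line $\mathcal I_n/\mathcal I_{n+1}$. By the projective bundle formula, the two push-forwards of $1/(x-s)$ are $1/Y(x)$ and the negative part of $Y(x+K)$, respectively. Riemann–Roch gives $P^\circ(\mathcal I_{n+1})=P^\circ(\mathcal I_n)e^{\mathbf R(s+K/2)}$. It follows that
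$$\sum_n(-q)^n\int_{X^{[n]}}P^\circ\Big(Y(x+K/2)+\frac{q\,e^{\mathbf R(x)}}{Y(x-K/2)}\Big)\quad\text{has no negative powers of }x.\tag{3.2}$$

The Künneth components of the negative coefficients of $Y(x+K/2)$ generate the augmentation ideal of $\mathbb D$. By induction on $n$, *Eq. (3.2) and the condition $Z(0)=1$ determine $Z$.* So it is enough to exhibit a solution.

### 3.2. The Solution

We try
$$Z=\exp\int_X\Phi(\mathbf R),\qquad \Phi=\Phi_0+K\Phi_1+K^2\Phi_2+\mathsf e\,\Phi_3 .$$
The $\Phi_i$ are functionals of a scalar germ $U$ and vanish at $U=0$. They are extended to $\mathbf R$ by Taylor expansion. It therefore suffices to check (3.2) for $\mathbf R=U$, with $K$ and $\mathsf e$ treated as formal variables of degrees $1$ and $2$, modulo degree $3$.

Since $\Delta^2=\mathsf e\Delta$, Eqs. (3.1) and (3.2) require that
$$\Big(y(x+K/2)+\frac{qe^{U}}{y(x-K/2)}\Big)(1+\mathsf e\kappa),\qquad y=x\,e^{\delta\Phi(\sigma_x)},\qquad \kappa=\tfrac12\delta^2\Phi_0(\sigma_x,\sigma_x),\tag{3.3}$$
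be *regular*, meaning holomorphic in a fixed disc around $x=0$ for small $q$.

Determine $v$ and $\gamma$ by $v=\gamma U_1$ and $q=\gamma^2e^{-U_0}$. The symbol $\oint$ means $\frac1{2\pi\mathrm i}$ times the integral over the boundary of the disc, on the sheet $|w|>1$. On that circle the functions in (3.3) will be holomorphic in $q$ near $0$.

**The first two orders.** Put
$$L=\log(\gamma w)+U_+(1/w)=\theta+\tfrac12(U+\log q)=\log x+O(x^{-2}).$$
Consider a variation $\delta U=f=F'$ at fixed $x$ and $q$. The form $\delta L\,dx$ is holomorphic on $|w|\ge1$, including $\infty$, and $\delta L(w)+\delta L(1/w)=f$. Hence $\delta L\,dx=dF_+(1/w)$. The function $\xi=F_+(1/w)-F_+(w)$ then satisfies
$$\xi'=2\delta\theta,\qquad \oint Fg\,dx=-\oint\xi g\,dx\tag{3.4}$$
for every $g=O(x^{-2})$ that is holomorphic outside the cut.

Write $g\equiv\tilde g$ if $(g-\tilde g)\sinh\theta$ is regular. The last integral in (3.4) depends only on the class of $g$. The class of $\tilde g$ contains a function $O(x^{-2})$, namely $[(w-w^{-1})\tilde g]_{<0}/(w-w^{-1})$, where the bracket keeps the negative powers of $x$.

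Put $\lambda=\log(2\sinh\theta)$, $C=\coth\theta$ and
$$\theta_1=-\big(\nu_+(1/w)+\tfrac12\log(1-w^{-2})\big)',\qquad 
\varpi=\theta_1+\tfrac12\lambda'=\tfrac12\big(\log w+\nu_+(w)-\nu_+(1/w)\big)'.$$
Note that $\varpi\equiv0$. Define $\Phi_0$ and $\Phi_1$ by
$$\delta\Phi_0=\oint F(L-\log x)\,dx,\qquad \delta\Phi_1=\oint F\theta_1\,dx=(F,\nu)-F^{\rm ev}.\tag{3.5}$$
Both one-forms are closed. For the first, $\delta^2\Phi_0(f,\tilde f)=-(F,\tilde F)$ is symmetric. The second equals $\frac12\oint\xi\,d\lambda$, whose variation is $\frac12\oint\tilde\delta\xi\,d\lambda-\oint C\,\delta\theta\,\tilde\delta\theta\,dx$. This is symmetric because $\tilde\delta\xi-\delta\tilde\xi$ is constant and odd under $w\to1/w$, hence zero.

In terms of the branch points $b_\pm=v\pm2\gamma$, the formula for $\delta^2\Phi_0$ gives
$$\kappa=-\frac1{32}\Big(\frac1{x-b_+}-\frac1{x-b_-}\Big)^2 .$$

**The last order.** Write $\log y+\frac18K^2L''=L+K\theta_1+K^2\theta_2+\mathsf e\theta_3$, and put $\Theta=\theta+K\theta_1+K^2\theta_2+\mathsf e\theta_3$. Up to an invertible regular factor, (3.3) equals $e^{K\Theta'/2}(1+\mathsf e\kappa)\cosh\Theta$. The term of order $1$ is regular, and so is the term of order $K$, since $\varpi\equiv0$. The remaining conditions are
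$$\theta_2\equiv C\Big(\frac{\lambda''}4-\frac{\lambda'^2}8+\frac{\theta'^2}8-\frac{\varpi^2}2\Big)-\frac12(C\varpi)',\qquad \theta_3\equiv-C\kappa .\tag{3.6}$$
Let $\theta_2,\theta_3=O(x^{-2})$ be defined by (3.6), and put $\Lambda=\oint FL''dx$. We have $\oint F\sigma_x\,dx=f-\hat A\,\mathrm{pt}\,f''$ and $\delta\Phi_0(f'')=\Lambda+f(0)$. So we must solve
$$\delta\Phi_2=-\oint\xi\theta_2\,dx-\frac\Lambda6-\frac{f(0)}{24},\qquad 
\delta\Phi_3=-\oint\xi\theta_3\,dx+\frac{\Lambda+f(0)}{12}.\tag{3.7}$$

Near a branch point $b$, write $\theta=\theta(b)+\beta\sqrt{x-b}+\cdots$ and $\lambda'=\frac1{2(x-b)}+\lambda_b+\cdots$. Integrating $\xi'=2\delta\theta$ gives
$$\xi C=-2\,\delta b+\big(\tfrac43\,\delta\log\beta-\tfrac23\beta^2\delta b\big)(x-b)+\cdots .$$
By (2.6), $\sum_b\delta\log\beta=\delta(2\hat\nu-\log\gamma)$. Put
$$J_1=\sum_b\beta^2\,\delta b,\qquad J_2=\sum_b\big(\tfrac14\lambda_b+\mathrm{Res}_b\,\varpi^2\big)\delta b .$$
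Taking residues at $b_\pm$, we find
$$\begin{aligned}
\oint\xi C\kappa\,dx&=-\tfrac1{24}\delta(2\hat\nu-\log\gamma)-\tfrac18\delta\log\gamma+\tfrac1{48}J_1,\\
-\oint\xi C\Big(\frac{\lambda''}4-\frac{\lambda'^2}8+\frac{\theta'^2}8-\frac{\varpi^2}2\Big)dx&=\tfrac5{24}\delta(2\hat\nu-\log\gamma)-\tfrac1{24}J_1-J_2 .
\end{aligned}\tag{3.8}$$

For the other two integrals, let $\varrho(x)$ be the affine function with $\varrho(b_\pm)=\delta b_\pm$. Its slope is $\delta\log\gamma=\frac12\delta U_0$, and the variation at fixed $w$ is $\delta+\varrho\,\partial_x$. We have
$$\tfrac12\delta(U,U)=\delta U_0-\oint(f+\varrho U')L'\,dx,\qquad U'L'=L'^2-\theta'^2+\tfrac14U'^2 .$$
Therefore
$$\Lambda=\delta\big[\tfrac12(U,U)-\log\gamma\big]-\tfrac14J_1.\tag{3.9}$$
Next, $\delta\lambda=(\delta+\varrho\,\partial_x)\nu-\varrho\lambda'$. Since $\theta_1^2=O(x^{-4})$, we also have $\oint\varrho\lambda'\varpi\,dx=\oint\varrho\,(\varpi^2+\lambda'^2/4)\,dx$. Therefore
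$$\tfrac12\oint\xi\,(C\varpi)'dx=-\oint\delta\lambda\,\varpi\,dx=-\tfrac12\delta\big[(\nu,\nu)+\nu_0\big]+\tfrac18\delta\log\gamma+J_2 .\tag{3.10}$$

When (3.8)–(3.10) are inserted in (3.7), both $J_1$ and $J_2$ cancel. What is left integrates to
$$\begin{aligned}
\Phi_2&=\tfrac5{12}\hat\nu-\tfrac12(\nu,\nu)-\tfrac12\nu_0-\tfrac1{12}(U,U)+\tfrac1{24}\big(U_0-U(0)\big),\\
\Phi_3&=-\tfrac1{12}\hat\nu+\tfrac1{24}(U,U)-\tfrac1{12}\big(U_0-U(0)\big).
\end{aligned}$$
This solves (3.2).

By (3.5), the terms of $\log Z$ that contain $V$ or $W$ are
$$W(0)-W_0+(W,U)-\tfrac12(V,V)+K(V,\nu)-KV^{\rm ev}.$$
Using $\mathsf e=12\chi-K^2$ and $P_{\mathbf U}(\mathcal O)=e^{-\hat AU(0)-W(0)}$, we obtain
$$P_{\mathbf U}(\mathcal O)\,Z=\exp\big(G-nU_0-2\hat\nu\big).$$
Extract the coefficient of $(-q)^n$ and change the variable to $\gamma$ by (2.10). The $\gamma$-circle covers the $q$-circle twice, and the result is $\mathsf M_1=I_1$.

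## 4. The Correlation Functions in Higher Rank

### 4.1. The Collisions of Nodes

Regard the $w_j$ as independent variables in an annulus $\rho^{-1}<|w|<\rho$, and $\psi_+$ as an arbitrary holomorphic function on $|w|<\rho$. The sum $\mathcal S$ is symmetric in the $w_j$. By (i), it is also invariant under $w_j\to1/w_j$, as one sees on replacing $a_j$ by $K-a_j$. Its possible poles lie on the divisors $w_j=\pm1$ and $w_i=w_j^{\pm1}$.

Near a generic point of $w_1=\pm1$, fix $a_2,\dots,a_{r-1}$. The dependence on $a_1$ is then $(-1)^{a_1K}SW(a_1)e^{a_1\cdot\alpha}$, where $\alpha$ is holomorphic and vanishes at $w_1=\pm1$. By (iii), the sum over $a_1$ cancels any pole of $(w_1-w_1^{-1})^{K^2+2-\chi}$.

Along $w_1=w_2$, the factor $\Gamma_{12}$ has order $(a_1-a_2)^2$. On a minimal surface this is non-negative by (ii). In general, (ii) and the bilinearity of the exponents factor $\mathcal S$ into the sum for the minimal model and one sum for each exceptional class. Each of the latter has at most a simple pole along $w_1=w_2$. It is also symmetric in $w_1$ and $w_2$, so it has no pole.

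Thus $\mathcal S$ has no poles in codimension one, and hence none at all. *It is a holomorphic function of the coefficients of the polynomial with roots $w_j+w_j^{-1}$, and of any parameters on which $\psi_+$ depends holomorphically.*

### 4.2. The Sum over Vortices

Let $r\geq2$ and $\chi(E)>(r-2)\chi$, and assume (2.12) in rank $r'=r-1$. From now on a prime refers to rank $r'$.

Both $\mathsf M_r$ and $I_r$ equal $e^{kU(0)-cV(0)-rW(0)}$ times a polynomial in the $\mathbf U_{[l]}$, $l>0$, which is homogeneous of degree $d$ when $\mathbf U_{[l]}$ has degree $l$. For $\mathsf M_r$ this is a count of dimensions. For $I_r$ it follows by rescaling $x$, $v$ and $\gamma$. *We may therefore take $\mathbf U$ to be a polynomial with arbitrarily small coefficients.* We fix all contours first and then choose $\mathbf U$ small.

In (2.3), put $a=a_1$, $n=n_1$, $m=-t_1$ and $E'=\oplus_{j>1}E_j$, so that $c'=c-a$. The coefficient of $t_1^0$ is an integral over $|m|=1$.

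Suppose for the moment that $a$ is the class of a smooth connected curve $\mathcal C$, of genus $g=1+a(a+K)/2$. Then $\mathrm{Eu}(\mathcal O(a)^{[n]})$ is the class of $\mathcal C^{[n]}\subset X^{[n]}$. Let $h$ and $\vartheta$ be the point class and the theta class on $\mathcal C^{[n]}$. The sequence $0\to\mathcal O\to I_Z(\mathcal C)\to\mathcal O_{\mathcal C}(\mathcal C-Z)\to0$ and the vanishing of $H^3(X,\mathbb Q)$ give
$$E_1=e^m+Q,\qquad \mathrm{ch}\,Q=e^{x_*}\big(a+(\tfrac12a^2-n-\vartheta)\,\mathrm{pt}\big),\qquad x_*=m-h.\tag{4.1}$$
Poincaré's formula [23] gives
$$\int_{\mathcal C^{[n]}}f(h)\,e^{\vartheta\beta(h)}=\mathrm{Coeff}_{h^n}\,f(h)\big(1+h\beta(h)\big)^g.\tag{4.2}$$
Any descendent integral against $\mathrm{Eu}(\mathcal O(a)^{[n]})$ is a polynomial in $a$, and so is its evaluation by (4.1) and (4.2). Very ample classes are Zariski dense among algebraic classes. Hence these rules hold for every algebraic $a$. For a basic class, $g=1+a^2$.

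The factors of (2.3) that couple $E_1$ to $E'$ form a potential for $E'$.

- The summand $e^m$ cancels the denominator and leaves $\mathrm{Eu}\,R\mathrm{Hom}(E',e^m)$. By Serre duality, this is the potential $-e^{K/2}\log(m-x)$.
- For the summand $Q$, Serre duality and the identity $\mathrm{ch}(Q^\vee)(e^{K/2}+e^{-K/2})=e^{-x_*}\big(-2a+(a^2-2n+2\vartheta)\mathrm{pt}\big)$ give the sign $(-1)^{\chi(Q,E')}=(-1)^{ac'+r'(a^2+n)}$ and the potential
$$2a\log(x_*-x)+\mathrm{pt}\,\big(2n-a^2+2\vartheta\,\partial_{x_*}\big)\log(x_*-x).\tag{4.3}$$

In addition,
$$P_{\mathbf U}(E_1)=\exp\big(-\hat AU(m)-W(m)-aV(x_*)+(n-\tfrac12a^2+\vartheta\,\partial_{x_*})U(x_*)\big).$$

What remains of (2.3) is $\mathsf M_{r'}$, with all weights shifted by $-m/r'$. Since $\chi(E')=\chi(E)-\chi+n>(r'-2)\chi$, the induction hypothesis applies for every $n\ge0$. The shift replaces the constraint $T'=0$ by $T'+m=0$.

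Let $\Omega'$ be (2.8) for the Chern classes that $E'$ has at $n=0$ and for the potential
$$\mathbf U'=\mathbf U-e^{K/2}\log(m-x)+2a\log(x_*-x).$$
The scalar part $U'$ does not involve $x_*$, so neither does $T'$. Take $|h|\le\frac12$ and $|\gamma|=\gamma_0$, with $\gamma_0$ small. Define large numbers $p$ and $z$ by
$$m=v+\gamma(p+p^{-1}),\qquad x_*=v+\gamma(z+z^{-1}).$$
Then $\log(m-x)=\log\gamma p+\ell_{1/p}$ and $\log(x_*-x)=\log\gamma z+\ell_{1/z}$. In particular,
$$T'+m=T+\gamma p.\tag{4.4}$$

The second term of (4.3) multiplies $\Omega'$ by $\exp\big(-(2n-a^2+2\vartheta\,\partial_{x_*})\log y\big)$, where now
$$y=\frac{(\gamma z)^{r'}e^{U_+(1/z)}}{1-1/(pz)}.$$
Lowering $c_2(E')$ by $n$ multiplies $\Omega'$ by $(-1)^{r'n}(\gamma^{2r'}e^{-U'_0})^n$. Altogether, the dependence on $n$ and $\vartheta$ is $B^n\exp(\vartheta\,\partial_{x_*}\log B)$, with
$$B=\frac{\gamma^{2r'}e^{U(x_*)-U_0'}}{y^2}=h\,\frac{\phi(1/z)}{\phi(z)},\qquad \phi(w)=w^r(1-p/w)\,e^{\tau(w)}.$$

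The function $B$ is holomorphic on $|h|\le\frac12$ and is of order $\gamma^{2r'}$. By (4.2), the sum over $n$ is a convergent geometric series on $|h|=\frac12$. It leaves one residue, at $h=B$, that is, at
$$\phi(z)=\phi(1/z).\tag{4.5}$$
The residue carries the factor $J^{g-1}$, where $J=1-h\,\partial_h\log B$. Hence
$$\mathsf M_r=\oint\frac{d\gamma}\gamma\oint\frac{dm}m\ \sum_a\frac{\mathcal R_a}{\partial_vT'}\bigg|_{T'+m=0},\tag{4.6}$$
where
$$\mathcal R_a=(-m)^{\chi(E)}(-1)^{ac'+r'a^2}SW(a)\,e^{-\hat AU(m)-W(m)-aV(x_*)}\big(yJe^{-U(x_*)/2}\big)^{a^2}\,\Omega'.$$

### 4.3. The New Node

We now deform the definition (2.6) to
$$\phi(w)-\phi(1/w)=(w-w^{-1})\,e^\nu\prod_{j=1}^{r-1}\big(w+w^{-1}-w_j-w_j^{-1}\big).\tag{4.7}$$
For $\mathbf U=0$, the left side divided by $w-w^{-1}$ is a monic polynomial of degree $r-1$ in $w+w^{-1}$. So for small $\mathbf U$, Weierstrass preparation gives (4.7), with $\nu$ small, on any prescribed discs in $p$ and in $w+w^{-1}$. Both $\nu$ and the coefficients of the product are holomorphic in $p$.

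Let $\Omega^{[p]}$ be (2.8) formed with these $w_j$ and this $\nu$. Then $\Omega^{[0]}=\Omega$, and $\Omega^{[p]}$ is holomorphic in $p$ by §4.1.

On the contour of (4.6), Eq. (4.5) says that $z$ is one of the nodes. We call it $w_1$ and put $a_1=a$. Since $e^{\theta'}=-p^{-1}\phi\,e^{-\ell_{1/p}/2}$, the other nodes are those of $\Omega'$, and
$$\begin{aligned}
U'&=U-\log\gamma p-\ell_{1/p}, & W'&=W-\tfrac18K^2(\log\gamma p+\ell_{1/p}),\\
\nu'&=\nu+\log(z/p)+\ell_{1/z}-\tfrac12\ell_{1/p},\qquad & \psi'&=\psi+\tilde a\,(\log\gamma z+\ell_{1/z})+\tfrac12K\log\gamma p .
\end{aligned}$$
Riemann–Roch and $a^2=aK$ give
$$k'=k+\hat A+\tfrac12a^2,\qquad -k'-\tfrac12c'K+\tfrac18r'K^2=\chi(E)-\chi,$$
$$d-d'=\chi-2\chi(E)+c'\tilde a-r'a^2,\qquad \epsilon'/\epsilon=(-1)^{\chi(E)+ac'}.$$

We compare $\mathcal R_a$ with the terms of $\Omega^{[p]}$ having $a_1=a$. Three identities are needed. First, (2.5) and $\tilde a^2=K^2$ give
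$$\begin{aligned}
G'-G={}&(\hat A+\tfrac12a^2)U_0+\hat AU_+(1/p)+W_0+W_+(1/p)+a\psi_0+\tilde a\psi_+(1/z)\\
&+(\chi(E)-\chi)\log\gamma p-c'\tilde a\log\gamma z+(2-\chi)\log(z/p)\\
&+(K^2+2-\chi-a^2)\log(1-z^{-2})-\log(1-p^{-2}).
\end{aligned}\tag{4.8}$$
Second, for $j\geq2$ put $D_j=z+z^{-1}-w_j-w_j^{-1}$. The relation $(1-w_j/z)(1-zw_j)=-w_jD_j$, together with the same relation for $1/w_j$, gives
$$N'_j=N_j\,\Gamma_{1j}\,(-D_j)^{-a^2}.\tag{4.9}$$
Third, $J=(x_*-m)\,\partial_{x_*}\log\big(\phi(z)/\phi(1/z)\big)$ and $x_*-m=\gamma z(1-p/z)\big(1-1/(pz)\big)$. Differentiating (4.7) at $w=z$ therefore gives
$$yJ\,e^{(U_0-U(x_*))/2}=\gamma^{r'}(z-z^{-1})\,e^{\nu(x_*)}\prod_{j\ge2}D_j.\tag{4.10}$$

Now divide a term of $\mathcal R_a$ by the corresponding term of $\Omega^{[p]}$, which contains the factor $N_1$.

- The terms in $\psi$, $V$ and $\nu$ add up to $a\psi(x_*)-aV(x_*)+a^2\nu(x_*)=0$.
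- The factors $D_j$ and $1-z^{-2}$ cancel, and so do the signs.
- The exponent of $z$ is $a^2-K^2+\tilde a(a-K)=0$.
- The exponent of $\gamma$ is $-\chi(E)$.
- The terms in $U$ and $W$ leave $-\hat AU_+(p)-W_+(p)$.

The quotient does not depend on the $a_j$. We conclude that
$$\sum_a\mathcal R_a=\Big(\frac{mp}\gamma\Big)^{\chi(E)}\frac{e^{-\hat AU_+(p)-W_+(p)}}{p^2-1}\ \Omega^{[p]}.\tag{4.11}$$

### 4.4. The Contour Deformation

The integrand of (4.6) is the residue, along $T'+m=0$, of a form in $v$, $\gamma$ and $m$. At fixed $v$ and $\gamma$ we have $dm=\gamma(1-p^{-2})\,dp$. Using (4.4) and (4.11), we find
$$\mathsf M_r=\oint\frac{d\gamma}\gamma\oint\frac{dp}p\ \Big(1+\frac{v}\gamma\,p+p^2\Big)^{\chi(E)-1}e^{-\hat AU_+(p)-W_+(p)}\ \frac{\Omega^{[p]}}{\partial_vT}\bigg|_{T=-\gamma p}.\tag{4.12}$$

For $\mathbf U=0$ the constraint is $v=-\gamma p/r$, and the circle $|m|=1$ becomes a large loop winding once around $p=0$. For small $\mathbf U$ the constraint still has a holomorphic solution $v(\gamma,p)$ on a disc containing this loop, and $\partial_vT\neq0$ there.

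We have $\chi(E)\geq1$, and $\Omega^{[p]}$ is holomorphic on the disc. So the only pole is the simple pole at $p=0$, whose contribution is $I_r$. This proves (2.12), and with it the theorem. ∎

## 5. Some Consequences

### 5.1. On the dependence on the $spin^c$ structures

Take the potential (2.2) with $N_f\le2r$, which covers the asymptotically free theories and the critical one. Define $\kappa_f$ and small $\eta_f$ by
$$1+x/m_f=\kappa_f(1+\eta_fw)(1+\eta_f/w).$$
The constraint is $rv=\gamma\sum_f\eta_f$, and the nodes solve
$$w^{r}\prod_f(1+\eta_f/w)=w^{-r}\prod_f(1+\eta_fw).$$
The difference of the two sides is a Laurent polynomial of degree $r$. Its leading coefficient $\rho$ equals $1$ for $N_f<2r$ and $1-\prod_f\eta_f$ for $N_f=2r$. Hence $\nu=\log\rho-\frac12\sum_f\ell_{-\eta_f}$, and (2.5) gives
$$\begin{aligned}
e^G&=\rho^{\,cK+2-\chi}\prod_f\frac{\kappa_f^{-\chi(E\otimes l_f)}}{1-\eta_f^2}\ \prod_{f<g}(1-\eta_f\eta_g)^{-\chi-\frac12(l_f-l_g)^2+\frac12K(l_f+l_g)},\\
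\psi_+(w)&=\sum_fl_f\log(1+\eta_fw).
\end{aligned}\tag{5.1}$$
*Thus $\Omega$ is a finite sum of explicit products of algebraic functions, and the $spin^c$ structures of [1] enter only through the exponents.*

As a check, take $r=1$, $c=0$ and two unit masses. Then $q=\eta^2$ and $\kappa^{-1}=\rho=1-q$. Formula (2.9) gives $\int_{X^{[n]}}c(l_1^{[n]})\,c(l_2^{[n]})=\binom{l_1l_2}n$, which counts the $n$-element subsets of the intersection of two curves.

### 5.2. On the Donaldson invariants

We first put (2.9) in the form of a generating function. Evaluate $P_{\mathbf U}$ on $\mathbb E\otimes(\det\mathbb E)^{-1/r}$, which amounts to taking $b=-c/r$ in (2.11). Then change the variable to $\mathsf z=\mathrm i\gamma e^{-U_0/2r}$ by (2.10). The correlation function becomes the coefficient of $\mathsf z^d$ in
$$r^{2-\chi}\Big(\frac{\dot\theta(1)\dot\theta(-1)}{r^2}\Big)^{-\chi/2}e^{G^\circ}\sum_{a_1,\dots,a_{r-1}}\prod_je^{-2\pi\mathrm i\,j\,a_jc/r}N^\circ_j\prod_{i<j}\Gamma_{ij},\tag{5.2}$$
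where
$$\begin{aligned}
G^\circ&=\Big(\frac{r^2-1}{2r}\chi-r\hat A\Big)U_0+\big(\tfrac\chi2-\tfrac{K^2}8\big)(U,U)-rW_0+(W,U)-\tfrac12(\psi,\psi)-K\psi^{\rm ev},\\
N_j^\circ&=(-1)^{a_jK}SW(a_j)\,(w_j-w_j^{-1})^{K^2}\,w_j^{\tilde a_jK}\,e^{-a_j\psi_+(w_j)-(K-a_j)\psi_+(1/w_j)}.
\end{aligned}$$

For $L\in H^2(X)$, the Donaldson observable $\exp(\mu(L)+u\,\mu(\mathrm{pt}))$ has potential $Lx+\frac12ux^2\,\mathrm{pt}$. In this case $v=\nu=0$ and $w_j=e^{\pi\mathrm ij/r}$. Put
$$\beta_{ij}=\frac{\sin\frac{\pi(i+j)}{2r}}{\sin\frac{\pi|j-i|}{2r}},\qquad B_r=r\prod_{1\le i<j<r}2\sin\frac{\pi(i+j)}{2r}.$$
For $i<j$ we have
$$\Gamma_{ij}=\mathrm i^{-K\tilde a_j}\,w_i^{K\tilde a_i/2}\,w_j^{K\tilde a_j/2}\,\Big(2\sin\frac{\pi(i+j)}{2r}\Big)^{K^2}\beta_{ij}^{-(a_i-a_j)^2}.$$
The phases that these factors and $N_j^\circ$ attach to the $j$-th node multiply to $\mathrm i^{K\tilde a_j+K^2}(-1)^{a_jK}=1$. Also $\prod_j2\sin(\pi j/r)=r$.

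After relabelling $j\to r-j$, we find that *the $SU(r)$ Donaldson invariant is the coefficient of $\mathsf z^d$ in*
$$r^{2-\chi}B_r^{K^2}\,e^{(L^2/2+ru)\mathsf z^2}\sum_{a_1,\dots,a_{r-1}}\prod_je^{2\pi\mathrm i\,j\,a_jc/r}\,SW(a_j)\,e^{-\mathsf z\sin(\pi j/r)\,\tilde a_jL}\prod_{i<j}\beta_{ij}^{-(a_i-a_j)^2}.\tag{5.3}$$
For $r=2$ this is Witten's formula, proved for projective surfaces in [9].

For general $r$, Eq. (5.3) is Göttsche's explicit form [11] of the Mariño–Moore conjecture, except that he writes the constant as $\sum_J\prod_{i\in J,\,j\notin J}\beta_{ij}$, summed over $J\subset\{1,\dots,r-1\}$. The two constants agree. To see this, repeat the computation above formally with $K^2=-1$, $a_j\in\{0,K\}$, $SW=1$ and $\psi=0$. It gives
$$B_r^{-1}\sum_J\prod_{i\in J,\,j\notin J}\beta_{ij}=\sum_{\varepsilon_j=\pm1}\ \prod_{i\le j}\big(1-w_i^{\varepsilon_i}w_j^{\varepsilon_j}\big)^{-1}.$$
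The right side is the Lefschetz sum for the structure sheaf of the Lagrangian Grassmannian, so it equals $1$.

### 5.3. On the virtual Segre numbers

Let $\alpha\in K(X)$ have any rank $s\in\mathbb Z$. The virtual Segre numbers of [10] are given by (5.2) with
$$\mathbf U=\mathrm{ch}(\alpha)\,e^{-K/2}\log(1+x)+Lx+\tfrac12ux^2\,\mathrm{pt}.$$
Write $1+x=\kappa(1+\eta w)(1+\eta/w)$, and put $\sigma=s/r$ and $t=-\kappa\eta^2$. The constraint $T=0$ gives
$$v=-\sigma t,\qquad \kappa=1+(1-\sigma)t,\qquad \bar\kappa:=\kappa(1-\eta^2)=1+(2-\sigma)t,\qquad \mathsf z^2=t\kappa^{1-\sigma},$$
and $\dot\theta(1)\dot\theta(-1)/r^2=\big(1+(1-\sigma)(2-\sigma)t\big)/\bar\kappa$. By (2.5), the factors of (5.2) that involve neither $K$ nor the $a_j$ are $r^{2-\chi}$ and the following.

| Exponent | Base |
|---|---|
| $c_2(\alpha)$ | $\kappa^{r-s}\,\bar\kappa^{\,s}$ |
| $c_1(\alpha)^2$ | $\kappa^{(s-r-1)/2}\,\bar\kappa^{(1-s)/2}$ |
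| $\chi$ | $\kappa^{(s^2-(r+1/r)s)/2}\,\bar\kappa^{(1-s^2)/2}\,\big(1+(1-\sigma)(2-\sigma)t\big)^{-1/2}$ |
| $L^2$ | $\exp(t\kappa/2)$ |
| $c_1(\alpha)L$ | $\exp t$ |
| $u$ | $\exp\big(rt\,(1+\frac12(1-\sigma)(2-\sigma)t)\big)$ |

These are the six series, and the change of variable, predicted in [10].

Since $a_jK=a_j^2$, the remaining factors are universal series raised to the powers $c_1(\alpha)K$, $K^2$, $c_1(\alpha)a_j$ and $a_ia_j$, together with exponentials of universal multiples of $LK$ and $La_j$. After relabelling $j\to r-j$, this is the conjectured shape.

It remains to see that these series are algebraic. The nodes solve $w^{2r}(1+\eta/w)^s=(1+\eta w)^s$, so they are algebraic in $\mathsf z$. By (2.6), $e^{2\nu}$ is a rational function of $w$ with algebraic coefficients. Hence $\nu-\nu_0$ is a finite half-integral combination of functions $\ell_\zeta$ with algebraic $\zeta$, and algebraicity follows from (2.5). *This proves Conjecture 2.8 of [10] for all $r$ and $s$, and (5.2) supplies the functions that it leaves undetermined.*

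### 5.4. Summary and limits

The reduction to abelian Seiberg–Witten invariants proposed in [1] holds, with explicit coefficients, for the instanton correlation functions of every $SU(r)$ theory with fundamental matter. Apart from standard facts on Hilbert schemes and symmetric products, the proof uses only Mochizuki's theorem and (i)–(iii). It makes no assumption about the low energy theory.

The theorem concerns projective surfaces with $b_1=0$ and $p_g>0$, and moduli spaces without strictly semistable sheaves. It does not include the contributions of the reducible fixed loci of the monopole moduli space. The right side of (2.9) makes sense on any four-manifold of simple type with $b_1=0$ and odd $b_2^+>1$, but we have not proved the formula in that generality.
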